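\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem*{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\Cl{\operatorname{Cl}}
\def\Dec{\operatorname{Dec}}
\def\pr{\operatorname{pr}}

\begin{document}

\title{Optimal degree bounds for Cox rings of K3-surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Cox ring of any K3-surface of Picard number $\varrho$ and discriminant $d$ is generated in degrees $w$ with $w^2 \le \max(\varrho d, C)$, where $C$ is an absolute constant. The value $\varrho d$ is attained for every Picard number. Moreover, we determine the number of generators in each degree with $w^2 > C\sqrt d$, and show that for $w^2=\sqrt{2d}$ it need not be determined by the Picard lattice. A degree bound for hyperk\"ahler manifolds is also given.
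\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective K3-surface. Its Cox ring is the graded algebra
$$
\mathcal R(X) \ := \ \bigoplus_{w \in \Cl(X)} H^0(X,w).
$$
Artebani, Hausen and Laface proved that $\mathcal R(X)$ is finitely generated precisely when the effective cone is rational polyhedral~\cite[Thm.~2.7]{AHL}. For extensions to other Calabi--Yau varieties and pairs see~\cite{McK} and~\cite{To}, and for the infinitely generated case see~\cite{OYZ}. The degrees of the generators were studied by Ottem~\cite{Ot} and by Artebani, Correa Deisler and Laface~\cite{ACL}. The latter showed that one needs only classes of $(-2)$-curves, sums of at most three members of the Hilbert basis of the nef cone, and classes $2(F+F')$ with elliptic curves satisfying $F\cdot F'=2$. This led to explicit lists in Picard numbers three and four~\cite{ACL}, \cite{ACR}. The condition is necessary but not sufficient, and it refers to a Hilbert basis that has to be computed for each surface.

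Our first aim is to replace the criterion of~\cite{AHL} by a sharp numerical statement, with no hypothesis on the effective cone. Let $\varrho$ be the Picard number of $X$ and $d$ the absolute value of the discriminant of $\Cl(X)$. We obtain the following, see Corollary~\ref{cor:bound} and Proposition~\ref{prop:sharp}.

\begin{introthm}
There is an absolute constant $C_1$ such that the Cox ring of every K3-surface is generated in degrees $w$ with
$$
w^2 \ \le \ \max(\varrho\, d,\ C_1).
$$
For each $1 \le \varrho \le 20$ there are K3-surfaces with arbitrarily large $d$ whose Cox ring needs a generator with $w^2 = \varrho\, d$.
\end{introthm}

Generators can be chosen to define irreducible curves, and by Sterk~\cite{St} the classes of such curves of bounded self-intersection form finitely many orbits under $\operatorname{Aut}(X)$. This group is finite when the effective cone is polyhedral. Thus the theorem contains the nontrivial implication of the criterion of~\cite{AHL}. Up to a constant factor, $d$ may even be replaced by the exponent of the discriminant group, see Theorem~\ref{thm:form}.

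Our second aim is to find the generators exactly. We do so, for all Picard numbers, as soon as $w^2$ exceeds a fixed multiple of $\sqrt d$, see Theorem~\ref{thm:large}.

\begin{introthm}
There is an absolute constant $C_2$ with the following property. Let $w$ be a nef class on a K3-surface $X$ with $w^2 > C_2\sqrt d$. Then $\mathcal R(X)$ needs a generator of degree $w$ if and only if there is a nef and big class $h$ such that the set $\cK$ of irreducible curves orthogonal to $h$ satisfies:
\begin{enumerate}
\item[(a)] no $A \in \Cl(X)$ has $0 < h\cdot A < h \cdot w$ and $0 \le A\cdot E \le w \cdot E$ for all $E \in \cK$;
\item[(b)] after contracting the curves of $\cK$ orthogonal to $w$, the images of all curves of $\cK$ have a point in common.
\end{enumerate}
The number of generators of degree $w$ is then $w^2/2+2$ if $\cK = \emptyset$, it is $w\cdot E+1$ if $\cK=\{E\}$, and it is one otherwise.
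\end{introthm}

Here (b) is void for $\cK=\emptyset$. Since $\cK$ is an ADE configuration, both conditions can be read off from the Picard lattice and its nef cone. Up to the value of $C_2$, no criterion of this kind can hold in a larger range, see Proposition~\ref{prop:jump}.

\begin{introthm}
For infinitely many $d$ there are two K3-surfaces of Picard number three with the same Picard lattice and ample cone, and an ample class $w$ with $w^2=\sqrt{2d}$, such that exactly one of the two Cox rings needs a generator of degree~$w$.
\end{introthm}

The proofs of the first two theorems combine vanishing theorems with the geometry of numbers. In Section~\ref{sec:hk} the same method yields a degree bound for hyperk\"ahler manifolds of any dimension.

Our constants $C_1$ and $C_2$ are effective but large, and we do not determine their best values. A double plane of Picard number one shows $C_1 \ge 18$. Thus, for finitely many lattices of small discriminant, we leave open whether $w^2 \le \max(\varrho d,18)$ holds.

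\section{Generators and multiplication maps}
\label{sec:mult}

In this section we fix notation and provide two surjectivity criteria. Curves are irreducible and reduced, and we write $H^i(w)$ for $H^i(X,w)$. For $w \ne 0$, let $\Dec(w) \subseteq H^0(w)$ be the span of the sections whose divisor is not prime. By the graded Nakayama lemma, every minimal homogeneous system of generators of $\mathcal R(X)$, finite or not, has exactly
$$
\gamma(w) \ := \ \dim H^0(w)/\Dec(w)
$$
members of degree $w$. If $\gamma(w)>0$, then $w$ is the class of a prime divisor. On a K3-surface it is then nef or the class of a $(-2)$-curve.

A \emph{root} is a class $\delta$ with $\delta^2=-2$. We use the following facts on K3-surfaces. The moving part of a complete linear system is base point free. A nef class is base point free unless it equals $jF+E$ with $j\ge2$, an elliptic curve $F$ and a $(-2)$-curve $E$ with $E\cdot F=1$; in particular, twice a nef class is base point free~\cite{SD}. If $v$ is effective, $v^2>0$ and $v\cdot\delta \ge -1$ for all effective roots $\delta$, then $h^1(v)=0$, see~\cite{KL}.

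The first criterion is the Koszul argument of Castelnuovo and Mumford; versions of it are used in~\cite{AHL}, \cite{Ot} and~\cite{ACL}.

\begin{lemma}
\label{lem:koszul}
Let $A \ne 0,w$ be a base point free class on a smooth projective variety of dimension $m$. If $h^i(w-(i+1)A)=0$ for $1 \le i \le m$, then $\gamma(w)=0$. If the canonical class is trivial, this applies whenever $w-(m+1)A$ is nef and big.
\end{lemma}

\begin{proof}
Take $m+1$ sections of $A$ without common zero. Their Koszul complex is exact, and twisting it by $w$ shows that $H^0(w-A)^{m+1} \to H^0(w)$ is onto. The supplement follows from Kawamata--Viehweg vanishing.
\end{proof}

The second criterion uses an unstable vector bundle, in the manner of Lazarsfeld~\cite{La} and Reider~\cite{Re}. A sheaf $G$ of rank $r$ has Mukai vector $(r,c_1(G),s)$, where $s = \chi(G)-r$. If $G$ is stable, then $2rs \le c_1(G)^2+2$.

\begin{proposition}
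\label{prop:two}
Let $\lambda$ be a rational ample class on a K3-surface $X$ such that the degree $\lambda\cdot u$ is an integer for all $u \in \Cl(X)$. Let $w=A+B$ with big and base point free classes $A,B$ of degree one. Assume that $A^2+B^2$ is maximal among all decompositions of $w$ into two classes of degree one, and that $h^0(A)h^0(B) \ge h^0(w)$. Then $H^0(A)\otimes H^0(B) \to H^0(w)$ is surjective.
\end{proposition}

\begin{proof}
Write $A^2=2a$ and $B^2=2b$, where we may assume $a \le b$. Let $S$ be the dual of the kernel of $H^0(A)\otimes\OO_X \to \OO_X(A)$. It is globally generated, has Mukai vector $(a+1,A,1)$, and satisfies $h^1(S)=h^0(S^\vee)=0$. Suppose that the multiplication map is not onto. Then $H^1(S^\vee(B)) \ne 0$, and Serre duality gives a non-split extension
$$
0 \ \to \ S \ \to \ G \ \to \ \OO_X(B) \ \to \ 0.
$$
Both $S$ and $G$ are globally generated and have no nonzero map to $\OO_X$. Hence all their nonzero torsion free quotients have degree at least one.

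The bundle $G$ has degree two and Mukai vector $(a+2,w,b+2)$. Since $2(a+2)(b+2) \ge w^2+4$, it is not slope stable. A saturated destabilizing subsheaf must have degree one and rank at most $(a+2)/2$. Let $G_1$ be a saturated subsheaf of degree one and minimal rank, and set $G_2 := G/G_1$. Both $G_i$ have degree one, and their subsheaves of smaller rank have degree at most zero. So they are stable. Their Mukai vectors $(r_i,D_i,s_i)$ satisfy $r_1 \le r_2$ and $s_1+s_2=b+2$. Moreover $D_2^2 \ge 0$, because $G_2$ is globally generated.

Suppose $r_1=1$. Then $G_1$ is a line bundle. It does not lie in $S$, since $S/G_1$ would be a nonzero torsion free quotient of degree zero. So $G_1 \to \OO_X(B)$ is nonzero, hence an isomorphism by degree, and the extension splits. Therefore $r_1 \ge 2$. Now
$$
2(b+2) \ \le \ r_1s_1+r_2s_2 \quad \text{if } s_2 \ge 0,
\qquad
2(b+2) \ \le \ r_1s_1 \quad \text{if } s_2<0 .
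$$
In both cases the right hand side is at most $(D_1^2+D_2^2)/2+2 \le a+b+2$. This contradicts $a \le b$.
\end{proof}

\section{Short vectors in the Picard lattice}
\label{sec:short}

Here we show that a generator degree of large square has bounded intersection with a positive vector of the dual lattice. Let $X$ be a K3-surface, $\Lambda := \Cl(X)$, and $\Lambda^* \subseteq \Lambda_\QQ$ the dual lattice. Let $e$ be the exponent of $\Lambda^*/\Lambda$. We write $x \ll y$ if $x \le cy$ with an absolute constant $c$; recall that $\varrho \le 20$.

\begin{theorem}
\label{thm:form}
There are absolute constants $C$ and $k_0$ such that every nef class $w$ with $\gamma(w)>0$ satisfies the following.
\begin{enumerate}
\item[(i)] One has $w^2 \le Ce$.
\item[(ii)] If $w^2 > C\sqrt d$, then there is a primitive $\lambda \in \Lambda^*$ with $\lambda^2>0$ and $0 < \lambda\cdot w \le k_0$.
\end{enumerate}
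\end{theorem}

Fix a nef class $w$ with $n := w^2>0$. We work with Hermite's majorant
$$
\|u\|^2 \ := \ \frac{2(w\cdot u)^2}{n} - u^2 .
$$
This is the Euclidean form obtained by changing the sign of the intersection form on $w^\perp$. The lattice $\Lambda$ has covolume $\sqrt d$, its Euclidean dual is isometric to $(\Lambda^*,\|\ \|)$, and one has $\|w\|=\sqrt n$ and $|u\cdot v| \le \|u\|\,\|v\|$. Let $P$ be the set of nonzero integral classes in the closed positive cone.

We fix a small absolute constant $0<\varepsilon<1$, specified in the next proof, and set $\eta := \varepsilon/5$. A root $\delta$ is called \emph{near} if $|w\cdot\delta| \le \varepsilon\sqrt n$. Near roots satisfy $\|\delta\|<2$.

\begin{lemma}
\label{lem:near}
If $\|u\| \ge 1/2$ for all $0 \ne u \in \Lambda$, then the near roots span a negative definite lattice.
\end{lemma}

\begin{proof}
Take a maximal linearly independent set of near roots. Its Gram matrix has entries of absolute value at most three, so it belongs to a finite list. If it is not negative definite, then some nonzero integral combination $u$ with absolutely bounded coefficients has $u^2 \ge 0$. This gives $\|u\|^2 \le 2(w\cdot u)^2/n \ll \varepsilon^2$, which is impossible for small $\varepsilon$.
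\end{proof}

\begin{lemma}
\label{lem:test}
Let $s>0$ and $v \in \Lambda_\RR$ with $\|v-sw\| \le \eta s\sqrt n$. Then $v$ lies in the positive cone, $v^2 \ge s^2n/2$, and $v\cdot\delta>0$ for every effective root $\delta$ that is not near.
\end{lemma}

\begin{proof}
We have $v\cdot w>0$ and $v^2 \ge (1-2\eta-\eta^2)s^2n$. If $w\cdot\delta>\varepsilon\sqrt n$, then $\|\delta\| \le 2(w\cdot\delta)/(\varepsilon\sqrt n)$, and hence $v\cdot\delta \ge (1-2\eta/\varepsilon)\,s\,(w\cdot\delta)>0$.
\end{proof}

\begin{proposition}
\label{prop:nosmall}
There are absolute constants $n_0$ and $c>0$ such that $n \ge n_0$ and $\gamma(w)>0$ imply $\|u\| \ge c\sqrt n$ for all $u \in P$.
\end{proposition}

\begin{proof}
Let $\cN$ be the set of near $(-2)$-curves. Any base point free class $A\ne0$ orthogonal to $\cN$ satisfies
\begin{equation}
\label{eq:big}
3\|A\| \ > \ \eta\sqrt n .
\end{equation}
Indeed, otherwise $w-3A$ is nef and big by Lemma~\ref{lem:test}, and Lemma~\ref{lem:koszul} gives $\gamma(w)=0$.

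Suppose that $0\ne u \in\Lambda$ has $\|u\|<1/2$. Then $u^2=0$, and we may assume $u \in P$. The moving part $A$ of $u$ is nonzero, and $w\cdot A \le w\cdot u$ gives $\|A\| \le \|u\|$. Thus $|A\cdot E|<1$, and so $A\cdot E=0$, for all $E \in \cN$. For large $n_0$ this contradicts~\eqref{eq:big}. Hence Lemma~\ref{lem:near} applies, and $\cN$ is an ADE configuration.

Now let $u \in P$, and let $u'$ be its projection to $\cN^\perp$ with respect to the intersection form. This is the average of $u$ over the Weyl group of $\cN$, so it is nonzero and lies in the closed positive cone. There are only finitely many ADE matrices of size at most $19$. Therefore $u'$ has bounded denominator, and $|u\cdot E| \le 2\|u\|$ for $E\in\cN$ yields $\|u'\| \ll \|u\|$.

Consider the Zariski decomposition $u'=A'+N$. The support of $N$ is again an ADE configuration, so the nef part $A'$ has bounded denominator. It is nonzero because $(u')^2 \ge 0$. It is orthogonal to every $E \in \cN$: this is clear if $E$ occurs in $N$, and otherwise $0 \le A'\cdot E=-N\cdot E \le 0$. Finally, $w\cdot A' \le w\cdot u'$ gives $\|A'\| \le \sqrt2\,\|u'\|$. A bounded multiple $A$ of $A'$ is integral and base point free, and~\eqref{eq:big} shows $\sqrt n \ll \|A\| \ll \|u\|$.
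\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:form}]
We may assume $n \ge n_0$. By Lemma~\ref{lem:test} and Proposition~\ref{prop:nosmall}, the ball with center $cw/2$ and radius $\eta c\sqrt n/2$ contains no point of $\Lambda$. The covering radius of a Euclidean lattice of rank $\varrho$ times the minimal length of its dual is at most $\varrho/2$, see~\cite{Ba}. Hence there is a primitive $\lambda \in \Lambda^*$ with
$$
\|\lambda\| \ \ll \ 1/\sqrt n,
\qquad\qquad
0 \ \le \ \lambda\cdot w \ \ll \ 1 .
$$
Note that $e\lambda \in \Lambda$. If $\lambda^2 \ne 0$, then $1/e \le |\lambda^2| \ll 1/n$. If $\lambda^2=0$, then $e\lambda \in P$, and $c\sqrt n \le e\|\lambda\| \ll e/\sqrt n$. This proves~(i).

For (ii), suppose $\lambda^2 \le 0$. The lattice $K := \Lambda\cap\lambda^\perp$ is then not negative definite, and its Euclidean covolume is $V = \sqrt d\,\|\lambda\| \ll \sqrt{d/n}$. Write $K_\RR=\RR z \oplus (K_\RR\cap w^\perp)$ with $\|z\|=1$, orthogonally for the majorant. This splitting is also orthogonal for the intersection form, so $z^2 \ge 0$. By Minkowski's theorem there is a nonzero $u=\alpha z+y \in K$ with $|\alpha| \ll V$ and $\|y\| \le 1$. Then $u^2 \ge -1$, and since $\Lambda$ is even, $u$ or $-u$ lies in $P$. We obtain $c\sqrt n \le \|u\| \ll 1+\sqrt{d/n}$, that is, $n \ll \sqrt d$.
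\end{proof}

\section{Generators of large degree}
\label{sec:large}

We now prove the main results. Conditions (a) and (b) are those of the introduction.

\begin{theorem}
\label{thm:large}
There is an absolute constant $C$ such that for every nef class $w$ on a K3-surface with $w^2>C\sqrt d$ the following statements are equivalent.
\begin{enumerate}
\item[(i)] One has $\gamma(w)>0$.
\item[(ii)] There is a nef and big class $h$ such that the set $\cK$ of curves orthogonal to $h$ satisfies {\rm(a)} and {\rm(b)}.
\end{enumerate}
In this case, $\gamma(w)$ equals $w^2/2+2$ if $\cK=\emptyset$, it equals $w\cdot E+1$ if $\cK=\{E\}$, and it equals one otherwise.
\end{theorem}

\begin{corollary}
\label{cor:bound}
Every class $w$ with $\gamma(w)>0$ satisfies $w^2 \le \max(\varrho d,C^2)$. If $w^2=\varrho d>C^2$, then $\Lambda\cap w^\perp$ is the root lattice $A_{\varrho-1}$.
\end{corollary}

Let $w$ be nef with $n=w^2>0$, and let $\lambda \in \Lambda^*$ be a primitive vector of the open positive cone. We call $\lambda\cdot u$ the \emph{level} of a class $u$, and set
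$$
k := \lambda\cdot w, \qquad K := \Lambda\cap\lambda^\perp, \qquad t := |\det K| = d\lambda^2 .
$$
The lattice $K$ is negative definite, so the set $\cK$ of curves of level zero is an ADE configuration. Let $M$ be the determinant of its Cartan matrix, with $M=1$ for $\cK=\emptyset$. We read (a) and (b) with $\lambda$ in place of $h$. The Hodge index theorem gives
\begin{equation}
\label{eq:hodge}
n \ \le \ k^2d/t,
\end{equation}
with equality only if $w$ is proportional to $\lambda$.

\begin{lemma}
\label{lem:level}
If {\rm(a)} and {\rm(b)} hold, then $k \le t$ and $k \le M \le \varrho$. Moreover, $M=\varrho$ holds only if $\cK$ is of type $A_{\varrho-1}$.
\end{lemma}

\begin{proof}
Take a class $u$ of level one. The orthogonal projection of $tu$ to $K_\QQ$ lies in $K$, and that of $Mu$ to $\QQ\cK$ lies in $\ZZ\cK$. Subtracting them gives classes of level $t$ and $M$ orthogonal to $\cK$. By~(a), both levels are at least $k$. By~(b), the configuration $\cK$ is connected or empty. A connected ADE diagram with $r$ vertices has determinant at most $r+1$, with equality only for $A_r$. Here $r \le \varrho-1$.
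\end{proof}

For the next three statements we assume $k \le k_0$ and $n>C\sqrt d$, where $k_0 \ge 20$ is as in Theorem~\ref{thm:form}. We call $v \in \Lambda$ \emph{close} if
$$
v \ = \ sw+x, \qquad 1/k \le s \le 1, \qquad x \in K_\RR, \qquad |x^2| \le c_1t .
$$
The absolute constant $c_1$ is taken large enough for the constructions below, and $C$ is then taken large in terms of $k_0$ and $c_1$. To produce close classes we use that a definite integral lattice of rank at most $19$ and determinant $D$ has covering radius $\ll\sqrt{|D|}$. This follows from Minkowski's second theorem, as all successive minima are at least one.

\begin{lemma}
\label{lem:close}
The class $\lambda$ is nef. Let $v$ be a close class with $v\cdot E \ge 0$ for all $E \in \cK$. Then $v$ is base point free, $v^2 \ge n/(2k^2)$, and $h^1(v)=h^1(v-\Delta)=0$ for every effective root $\Delta\in K$.
\end{lemma}

\begin{proof}
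We have $\|\lambda\|^2 \le 2k^2/n$. So near roots $\delta$ satisfy $|\lambda\cdot\delta|<1$ and lie in $K$. Suppose that a $(-2)$-curve $E$ has negative level. The reflected vector $\lambda+(\lambda\cdot E)E$ lies in the positive cone, so $k+(\lambda\cdot E)(w\cdot E)>0$. Then $w\cdot E<k$, and $E$ is near, a contradiction. Thus $\lambda$ is nef, and the effective roots of $K$ are the positive roots of $\cK$.

The projection of $w$ to $K_\RR$ has square $n-k^2d/t$. By Cauchy--Schwarz and~\eqref{eq:hodge}, every $x \in K_\RR$ therefore satisfies
$$
\|x\|^2 \ \le \ \Bigl(1+\frac{2k^2d}{tn}\Bigr)|x^2|
\ \le \ \frac{3k^2d}{n}\cdot\frac{|x^2|}{t}
\ \le \ \frac{3k_0^2\,n}{C^2}\cdot\frac{|x^2|}{t}.
$$
Hence Lemma~\ref{lem:test} applies to $v$ and to $v-\Delta$. Both lie in the positive cone, have square at least $n/(2k^2)$, and are positive on all effective roots outside $K$. So $v$ is nef and big. For positive roots $\delta$ of $\cK$ one has $\Delta\cdot\delta \le 1$, hence $(v-\Delta)\cdot\delta \ge -1$. This gives the vanishing. Finally, if $v=jF+E$ had a base point, then $j \le \lambda\cdot v \le k$, and $v^2=2j-2$ would be too small.
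\end{proof}

\begin{proposition}
\label{prop:nota}
If {\rm(a)} fails, then $\gamma(w)=0$.
\end{proposition}

\begin{proof}
First assume $\cK \ne \emptyset$, and let $A=sw+x$ violate~(a), where $x\in K_\RR$. Adding elements of $\ZZ\cK$, we can change each number $A\cdot E$, $E\in\cK$, separately by multiples of $M$. We move it towards $s(w\cdot E)$ until $|x\cdot E|<M$; it then still lies between $0$ and $w\cdot E$. The lattice $K\cap\cK^\perp$ has determinant at most $Mt$ in absolute value. Adding a suitable element of it, we achieve $|x^2| \ll t$.

Now Lemma~\ref{lem:close} applies to $A$ and to $B:=w-A$. Fix $E \in \cK$. Since $h^1(A-E)=h^1(B-E)=0$, the systems $|A|$ and $|B|$ cut complete systems of nonnegative degree on $E \cong \PP^1$. Thus $H^0(A)H^0(B)$ maps onto $H^0(E,w|_E)$. The sections vanishing on $E$ lie in $\Dec(w)$, so $\gamma(w)=0$.

Next assume $\cK=\emptyset$. Then $\lambda$ is ample and $k \ge 2$. Choose $A=w/k+x$ of level one with $|x^2|$ minimal. The classes $A$ and $w-A$ are close, and so is $w-2A$ if $k \ge 3$.

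For $k=2$, the choice of $A$ maximizes $A^2+(w-A)^2=n/2+2x^2$, and
$$
h^0(A)\,h^0(w-A) \ \ge \ (n/16)^2 \ \ge \ h^0(w).
$$
So Proposition~\ref{prop:two} applies. For $k \ge 3$ we have $h^1(w-2A)=0$. The class $3A-w$ has level at most zero, so $h^2(w-3A)=0$ unless $w=3A$. Hence Lemma~\ref{lem:koszul} applies if $w\ne 3A$. If $w=3A$, we use that $A^2>2$, so that the section ring of $A$ is generated in degrees at most two, see~\cite[Prop.~3.4]{AHL}.
\end{proof}

\begin{proposition}
\label{prop:count}
Assume {\rm(a)}. If {\rm(b)} fails, then $\gamma(w)=0$. If {\rm(b)} holds, then $\gamma(w)$ has the value stated in Theorem~\ref{thm:large}.
\end{proposition}

\begin{proof}
Let $A+B \in |w|$ with nonzero effective divisors $A,B$. If neither contains a curve of $\cK$, then both have positive level and are nonnegative on $\cK$, contradicting~(a). Therefore $\Dec(w)$ is the sum of the spaces $V_E$ of sections vanishing on $E$, where $E \in \cK$. Since $h^1(w-E)=0$ by Lemma~\ref{lem:close}, this settles the cases where $\cK$ has at most one member.

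Let $\cK$ have at least two members. For $E\in\cK$, form the union of $E$ with all curves of $\cK$ orthogonal to $w$, and let $Z_E$ be its connected component containing $E$. Condition~(b) says that the sets $Z_E$ have a common point.

We claim that $Z_E$ is the zero set of $V_E$. Clearly $V_E$ vanishes on $Z_E$. Conversely, start with the root $\Delta=E$. If $(w-\Delta)\cdot E'<0$ for some $E' \in \cK$, then $\Delta\cdot E'=1$ and $w\cdot E'=0$, and we replace $\Delta$ by the root $\Delta+E'$. This ends with a root $\Delta \ge E$, supported in $Z_E$, such that $w-\Delta$ is nonnegative on $\cK$. By Lemma~\ref{lem:close}, the class $w-\Delta$ is base point free, which proves the claim. Thus (b) holds if and only if $\Dec(w)$ has a common zero. In that case $\gamma(w)\ge1$, because $w$ is base point free.

Choose distinct $E,E' \in \cK$, meeting each other if this is possible. Then $h^1(w-E-E')=0$ by Lemma~\ref{lem:close}: either $E+E'$ is a root, or the curves of $\cK$ are pairwise disjoint and $w-E-E'$ is nonnegative on them. By the Koszul sequence, $V_E+V_{E'}$ consists of all sections vanishing on $E\cap E'$, which is empty or a reduced point. So $\gamma(w) \le 1$, and equality forces $\Dec(w)$ to have a common zero.
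\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Assume (i), and take $\lambda$ from Theorem~\ref{thm:form}~(ii). It is nef by Lemma~\ref{lem:close}. Propositions~\ref{prop:nota} and~\ref{prop:count} give (a) and (b) for any integral positive multiple $h$ of $\lambda$. Conversely, assume (ii), and let $\lambda$ be the primitive vector of $\Lambda^*$ on the ray of $h$. Lemma~\ref{lem:level} gives $k \le 20 \le k_0$. So Proposition~\ref{prop:count} yields (i) and the value of $\gamma(w)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bound}]
We may assume $n \ge d$ and $n>C^2$. Then $w$ is nef and $n>C\sqrt d$. By Theorem~\ref{thm:large}, Lemma~\ref{lem:level} and~\eqref{eq:hodge}, we have
$$
n \ \le \ k^2d/t \ \le \ kd \ \le \ Md \ \le \ \varrho d .
$$
In the case of equality, $w$ is proportional to $\lambda$ and $t=M=\varrho$. Then $\cK$ is of type $A_{\varrho-1}$ and generates $K=\Lambda\cap w^\perp$.
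\end{proof}

\section{Optimality of the bounds}
\label{sec:sharp}

In this section we show that neither the value $\varrho d$ in Corollary~\ref{cor:bound} nor the order $\sqrt d$ in Theorem~\ref{thm:large} can be lowered.

\begin{proposition}
\label{prop:sharp}
For all $1 \le \varrho \le 20$ and $m \ge 1$ there is a K3-surface with Picard number $\varrho$ and $d=2m\varrho+\varrho-1$ that carries a class $w$ with $w^2=\varrho d$ and $\gamma(w)>0$.
\end{proposition}

\begin{proof}
For $\varrho=1$ take the ample generator on a very general K3-surface of degree $2m$. For $\varrho \ge 2$ consider the lattice with basis $u,E_1,\dots,E_{\varrho-1}$, where $u^2=2m$, $E_i^2=-2$, consecutive basis vectors have product one, and all other products vanish. It is even and hyperbolic, with the stated $d$. Its discriminant group is cyclic, since the Gram matrix has a minor of size $\varrho-1$ equal to one. So it embeds primitively in the K3 lattice~\cite[Cor.~1.12.3]{Ni}, and is the Picard lattice of a K3-surface~\cite[Cor.~1.9]{Mo}.

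The primitive class $w := \varrho u+\sum_i(\varrho-i)E_i$ satisfies $w\cdot E_i=0$, $w\cdot u=d$ and $w^2=\varrho d$. Up to sign and the Weyl group, $w$ is nef and the $E_i$ are $(-2)$-curves. All products with $w$ are divisible by $d>1$, so $w$ is base point free. A member of $|w|$ not containing $E_1$ is disjoint from the whole chain of the $E_i$. The classes of its components are then multiples of $w$, so it is prime. Thus $\Dec(w)$ vanishes on $E_1$, and $\gamma(w)>0$.
\end{proof}

\begin{proposition}
\label{prop:jump}
For infinitely many $N$ there are K3-surfaces $X,X'$ with $\varrho=3$ and $d=2N^2$, an isometry $\Cl(X) \cong \Cl(X')$ preserving the ample cones, and an ample class $w$ with $w^2=2N$, such that $\gamma(w)=1$ on $X$ and $\gamma(w)=0$ on $X'$.
\end{proposition}

\begin{lemma}
\label{lem:jump}
Let $X$ be a K3-surface such that $\Cl(X)$ has a basis consisting of elliptic curves $F,F'$ and a $(-2)$-curve $L$, where $F\cdot L=0$, $F'\cdot L=3$ and $F\cdot F'=N \ge 4$. Then $|F|$ has exactly one reducible member $L+L'$, and $w := F+F'$ is ample. One has $\gamma(w)=1$ if the length two scheme $\xi := L\cap L'$ lies in a member of $|F'|$, and $\gamma(w)=0$ otherwise.
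\end{lemma}

\begin{proof}
The first two claims follow from $F^\perp=\ZZ F\oplus\ZZ L$ and $F'\cdot L'=N-3>0$. All products with $F$ are divisible by $N=w\cdot F$. So every non-prime member of $|w|$ contains $L$, $L'$ or a member of $|F|$.

Since $h^1(F')=0$, the sections vanishing on $L$ and those vanishing on $L'$ span the kernel of $H^0(w) \to H^0(\OO_\xi)$. For the same reason, $H^0(w)$ maps onto $H^0(w|_{L+L'})$. The latter maps onto $H^0(\OO_L(3))$, as $h^1(\OO_{L'}(N-5))=0$, and hence onto $H^0(\OO_\xi)$. Thus $\gamma(w)$ is the codimension of the image of $H^0(F)H^0(F')$ in $H^0(\OO_\xi)$. As $\xi$ lies in a member of $|F|$, this image has the same dimension as that of $H^0(F')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jump}]
We deform a special quartic. In $\PP^3$ take three concurrent coplanar lines $L_1,L,L_2$ and two general lines $\ell,\ell'$ meeting $L$. Their union $Z$ lies on no quadric and has $h^0(\OO_Z(2))=10$ and $h^1(\OO_Z(1))=0$. So its ideal sheaf is $3$-regular. Since $Z$ has planar singularities, a very general quartic $S \supset Z$ is smooth. For a reduced curve cut out by cubics, the class group of the very general quartic containing it is freely generated by the hyperplane class $H$ and the components of the curve~\cite{BN}. Thus $\Gamma := \Cl(S)$ has the basis $H,L_1,L,L_2,\ell,\ell'$.

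Consider the elliptic pencils $F_0 := H-\ell$, $F := H-\ell'$ and $F'_0 := H-L$. The first one has the sections $L_1,L_2,\ell'$ and $L_3 := H-L_1-L-L_2$. In the basis $L$, $L_2-L_1$, $L_3-L_1$, $\ell'-L_1$, the negative of the form on $F_0^\perp/\ZZ F_0$ is
$$
2p^2+3(x+y+z)^2+3x^2+3y^2+z^2 .
$$
Its only roots are $\pm L$. So $F_0$ has just one reducible fiber $L+Q$, where $Q$ is an irreducible conic. By symmetry, $F$ has a fiber $L+L'$ with an irreducible conic $L'$. The pencil $F'_0$ induces a map $f \colon L \to \PP^1$ of degree three. As $\ell+Q$ and $\ell'+L'$ belong to $|F'_0|$, the schemes $L\cap Q$ and $\xi := L\cap L'$ lie in two different fibers of $f$.

Let $\tau$ be the translation along $F_0$ taking $L_1$ to $L_2$. It preserves all fiber components, so it acts on $\Gamma$ as the Eichler transvection given by $F_0$ and $L_2-L_1$. Hence
$$
F'_j \ := \ \tau^j(F'_0) \ = \ F'_0+3j(L_2-L_1)+9j^2F_0,
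\qquad
F'_j\cdot L=3, \qquad F'_j\cdot F=18j^2+3 .
$$
The coefficients of $H$ and $\ell$ in $F'_j$ are coprime, so $F,F'_j,L$ form a basis of a primitive sublattice $\Lambda_j \subset \Gamma$. On $L$, the map $\tau$ acts as an element of the connected one-dimensional group $G = L\setminus Q$. It is the identity there, since $L_1$ and $L_2$ meet $L$ in the same point. Therefore, on $S$, the scheme $\xi$ lies in a member of $|F'_j|$ for every~$j$.

All these curves and pencils, and $\tau$, extend over the germ $T$ of deformations of $S$ preserving $\Gamma$. Moving $L_2$ in its plane keeps $Z$ $3$-regular, so the three lines are not concurrent at a general point of $T$. Thus $\tau|_L$ is the identity at $S$ but not everywhere on $T$. Consequently it has infinite order on a very general member $S'$ of $T$.

We claim that on $S'$ the scheme $\xi$ lies in a member of $|F'_j|$ for only finitely many $j$. Otherwise, by Zariski density, $g(\xi)$ lies in a fiber of $f$ for all $g \in G$. If $\xi$ is not reduced, then $f$ is ramified everywhere, which is absurd. If $\xi=\{p,g_0p\}$ with $1 \ne g_0 \in G$, then $f\circ g_0=f$. So $g_0$ has order three, $G$ is the multiplicative group, and $f$ is the quotient by $g_0$. But then $f$ separates the two points of $L\cap Q$, a contradiction.

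Fix a large $j$, and let $T_j \supset T$ be the smooth germ of deformations of $S$ preserving $\Lambda_j$. The curves $L,L'$ and the pencils $F,F'_j$ extend over $T_j$. The determinant of $H^0(F'_j) \to H^0(\OO_\xi)$ vanishes at $S$, but not identically on $T$. Let $D$ be a component of its zero divisor passing through $S$. Suppose that some integral class $v \notin \Lambda_j$ is algebraic along $D$. Then $D$ is the smooth hypersurface germ on which $v$ is algebraic. Since $S \in D$, we get $v \in \Gamma$, and hence $T \subset D$, which is false. So a very general $X \in D$ has Picard lattice $\Lambda_j$, as does a very general $X' \in T_j$. Lemma~\ref{lem:jump} gives the assertion with $N=18j^2+3$; the ample cones agree because both contain $w$.
\end{proof}

\section{Hyperk\"ahler manifolds}
\label{sec:hk}

We conclude with a bound in higher dimensions. Let $X$ be a projective irreducible holomorphic symplectic manifold of dimension $m$ with $b_2(X) \ge 6$. Products of classes and the discriminant $d$ now refer to the Beauville--Bogomolov form on $\Cl(X)$. A \emph{model} of $X$ is a birational manifold of the same kind. It has the same Cox ring, Picard lattice and deformation type.

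Let $\mu \ge 1$ be an integer such that $\mu F$ is base point free for every nef class $F$ with $F^2=0$ on every model of $X$. Such a number exists. Each $F$ is semiample by Engel and Mauri~\cite{EM}, and by the cone theorems~\cite{AV2}, \cite{MY} there are, up to isomorphism, only finitely many pairs of a model and a primitive $F$.

\begin{theorem}
\label{thm:hk}
The Cox ring of $X$ is generated in degrees $w$ with
$$
w^2 \ \le \ C'\max(d,\mu^2),
$$
where $C'$ depends only on the deformation type of $X$.
\end{theorem}

We use two known facts. First, there is a set of integral \emph{wall classes} $\delta$ with $-N \le \delta^2<0$ such that a class in the closed positive cone is nef if and only if it is nonnegative on all of them. Here $N\ge 1$ depends only on the deformation type~\cite{AV1}, \cite{AV2}. Secondly, the class of a prime divisor of positive square is nef on some model. Indeed, it is nonnegative on all prime divisors~\cite{Bo}, hence lies in the closure of the birational K\"ahler cone~\cite{Hu}, and the walls are locally finite in the positive cone.

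\begin{proof}[Proof of Theorem~\ref{thm:hk}]
All constants may now depend on the deformation type. Let $\gamma(w)>0$ and $n := w^2>0$. We may assume that $w$ is nef, and we use its majorant as in Section~\ref{sec:short}. For $0<\varepsilon \le 1$, let $U_\varepsilon$ be the span of the wall classes with $w\cdot\delta \le \varepsilon\sqrt n$. These satisfy $\|\delta\|^2 \le N+2$. The proof of Lemma~\ref{lem:test} applies to the remaining wall classes, with $\eta=\varepsilon/(5\sqrt N)$. So, by Lemma~\ref{lem:koszul}, every base point free class $A \ne 0$ orthogonal to $U_\varepsilon$ satisfies
\begin{equation}
\label{eq:hk}
(m+1)\|A\| \ > \ \eta\sqrt n .
\end{equation}

Suppose first that some nonzero class $u$ has $\|u\|^2<1/(N+2)$. Then $u^2=0$ and $u$ is orthogonal to $U_1$. We may assume $w\cdot u>0$, and claim that $u$ is nef. If $u\cdot\delta<0$ for a wall class $\delta$, then $\delta$ is orthogonal to $z=w+su$ for some $s \ge 0$. Since $z^2 \ge n$ and $z\cdot u=w\cdot u$, the majorant of $z$ satisfies $\|u\|_z \le \|u\|$. Also $\|\delta\|_z^2 \le N$. This gives $|u\cdot\delta|<1$, a contradiction. Now~\eqref{eq:hk}, applied to $A=\mu u$ and $\varepsilon=1$, yields $n \ll \mu^2$.

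Otherwise all successive minima of $\Cl(X)$ are bounded below, and its covering radius is $\ll\sqrt d$. As in Lemma~\ref{lem:near}, there is a constant $\varepsilon_0>0$ such that $U_{\varepsilon_0}$ is negative definite. For $\varepsilon \le \varepsilon_0$, choose a basis of $U_\varepsilon$ among the wall classes defining it. Its Gram matrix belongs to a finite list. So the projection $\pr$ to $U_\varepsilon^\perp$ has bounded norm and denominator, and $\|w-\pr(w)\| \ll \varepsilon\sqrt n$, all uniformly in $\varepsilon$.

Let $\theta>0$ be a small constant. For dimension reasons there is an $\varepsilon=\theta^i\varepsilon_0$ with $0 \le i \le b_2(X)$ such that $U_\varepsilon=U_{\theta\varepsilon}$. For this $\varepsilon$ we get $\|w-\pr(w)\| \le \eta\sqrt n/2$. Set $s := c_2\sqrt{d/n}$ with a large constant $c_2$, and choose a class $u$ nearest to $sw$. Then $\|\pr(u)-sw\| \le \eta s\sqrt n$. So $\pr(u)$ is nef and big, and it is orthogonal to $U_\varepsilon$. By Koll\'ar's effective base point free theorem~\cite{Ko}, a bounded multiple $A$ of $\pr(u)$ is base point free. Since $\|A\| \ll \sqrt d$, inequality~\eqref{eq:hk} gives $n \ll d$.
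\end{proof}

\end{document}
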